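# The critical catenoid has the least area among non-flat free boundary minimal surfaces in the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free boundary minimal surface in the unit ball of $\mathbb R^3$, other than an equatorial disc, has area at least that of the critical catenoid. Equality holds only for the critical catenoid. No assumption is made on topology, symmetry or embeddedness. This is the free boundary counterpart of the area theorem behind the Willmore conjecture. We also compute the fourth Almgren–Pitts width of the ball, and find the two smallest areas at which the infimum in the area-constrained free boundary Willmore problem is zero.

## 1. Introduction

Alessandroni and Kuwert [AK] study the Willmore energy $\mathcal W=\frac14\int H^2$, with prescribed area, on the class $\mathcal M(S)$ of immersed surfaces meeting $S=\partial\Omega$ orthogonally from inside. They construct critical discs of small area, and observe that unconstrained minimizers lie beyond a local approach.

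We treat the global problem in the open unit ball $B\subset\mathbb R^3$. There the absolute minimizers of $\mathcal W$ are the free boundary minimal surfaces, and the basic question is which areas they can have. For closed surfaces in $S^3$, Marques and Neves [MN1] proved that the Clifford torus is the minimal surface of least area after the equator. That theorem is the core of their proof of the Willmore conjecture.

The candidate in the ball is the *critical catenoid*
$$K=\Big\{\tfrac1{T\cosh T}(\cosh t\cos\theta,\ \cosh t\sin\theta,\ t):|t|\le T\Big\},\qquad T\tanh T=1 .$$
Its area is $|K|=2\pi/T\approx5.237$.

### Previous results

- The equatorial disc has the least area, $\pi$ (Fraser–Schoen [FS1]; Brendle [Br1] in all dimensions).
- The best lower bound I know for all other surfaces is $\pi^2/2\approx4.935$. It follows by applying [MN1] to the union of $\Sigma$ with its inversion in $\partial B$, which has Willmore energy $4|\Sigma|$ (compare [Vo]).
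- $K$ has Morse index four [De, SZ, Tr].
- $K$ is the only embedded free boundary minimal annulus. This was proved under symmetry assumptions by McGrath [Mc], and recently in general by Parise and Zhu [PZ].

Whether $K$ has the second least area among all topological types is recorded as an open question in [FKS]. The first three widths of $B$ equal $\pi$, and the fourth is recorded as unknown in [Chu].

### New results

**Theorem A.** *Let $\Sigma$ be a compact connected immersed free boundary minimal surface in the unit ball of $\mathbb R^3$ which is not an equatorial disc. Then $|\Sigma|\ge|K|$, with equality if and only if $\Sigma$ is congruent to $K$.*

**Theorem B.** *The fourth Almgren–Pitts width of the unit ball is $\omega_4=|K|$.*

Let $\beta(s)$ be the infimum of $\mathcal W$ over all compact connected surfaces in $\mathcal M(\partial B)$ with nonempty boundary and area $s$, of any topological type.

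**Corollary C.** *For $0<s\le|K|$, we have $\beta(s)=0$ if and only if $s=\pi$ or $s=|K|$.*

### Method

Two ingredients of [MN1] are, to my knowledge, unavailable in the ball. Conformal maps are not known to decrease the area of a free boundary minimal surface. There is also no analogue of Urbano's index theorem [Ur]. We avoid both.

In Section 3 we cut $\Sigma$ by a plane through the origin and move its two halves independently, by equidistant surfaces in the hyperbolic metrics of the two half-spaces. This decreases Euclidean area and gives $\omega_4\le|\Sigma|$. The construction was suggested by the two-piece property [Ro, LM] and by Brendle's conformal change of metric by a static potential [Br2].

In Section 4 an equipartition argument gives $\omega^G\le\omega_4$, where $\omega^G$ is the one-parameter width for sets with three reflection symmetries. This is a Lusternik–Schnirelmann inequality in the spirit of Gromov and Guth [Gu], except that the partition moves. It reduces the classification to symmetric surfaces, which we treat in Section 5.

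The closed problem in higher-dimensional spheres (the Solomon–Yau conjecture) is reported in [X] to have been settled recently. I have not compared methods with that work, and it is not used here.

## 2. Conventions and quoted results

Write $x_a=x\cdot a$ and $\nu_a=\nu\cdot a$. For $E\subset B$, let $P(E;U)$ be the perimeter of $E$ in $U$, and put $P(E)=P(E;B)$. Sets are taken modulo null sets, with the $L^1$ metric. Relative mod 2 cycles in $B$ are identified with sets of finite perimeter modulo complementation.

A family of sets has *no concentration* if $P(E;B\cap B_r(q))\to0$ as $r\to0$, uniformly in $E$ and $q$.

Let $\tilde X\to X$ be a double cover of a finite complex, with deck transformation $x\mapsto-x$ and class $\lambda\in H^1(X;\mathbb Z_2)$. Suppose $\lambda^4\ne0$. A *4-sweepout* is a continuous family $\Psi(x)$, $x\in\tilde X$, with no concentration and with $\Psi(-x)=B\setminus\Psi(x)$. The fourth width [Gu, LMN] is
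$$\omega_4=\inf_\Psi\ \sup_xP(\Psi(x)).$$

Let $G\cong\mathbb Z_2^3$ be generated by the reflections in the coordinate planes. Put $\omega^G=\inf\sup_tP(E_t)$, where the infimum is over continuous paths $(E_t)_{t\in[0,1]}$ of $G$-invariant sets with no concentration and $E_1=B\setminus E_0$.

We use the following known results.

**(F1)** [FS1, Vo] A compact immersed free boundary minimal surface in $B$ has area at least $\pi$. If its area is less than $2\pi$, it is embedded.

**(F2)** [Ni, Mc] A free boundary minimal disc in $B$ is equatorial. A $G$-invariant embedded free boundary minimal annulus in $B$ is congruent to $K$.

**(F3)** [BS] If $E$ has half the volume of $B$, then $P(E)\ge\pi$, with equality only for half-balls.

**(F4)** (Equivariant min-max: T. Wang [Wa1]; see also [Wa2, §3].) There are disjoint, connected, smooth, embedded free boundary minimal surfaces $\Sigma_i$ with $G$-invariant union, and positive integers $m_i$, such that $\omega^G=\sum m_i|\Sigma_i|$. They are properly embedded because $B$ is strictly convex.

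Every path in the definition of $\omega^G$ contains an invariant set of half volume. The least perimeter among such sets is attained, and no half-ball is invariant. So (F3) gives
$$\omega^G>\pi.\tag{1}$$

In Sections 3 and 5, $\Sigma$ is a compact, connected, properly embedded, **non-flat** free boundary minimal surface. It bounds an open set $E\subset B$ with outer normal $\nu$. Its principal curvatures are $\pm\kappa$ with $\kappa\ge0$, and its outer conormal is $\eta=x$. By analyticity, for each unit vector $a$,
$$\kappa>0,\qquad x_a\ne0,\qquad|\nu_a|<1\qquad\text{almost everywhere on }\Sigma.\tag{2}$$
The function $x_a$ is harmonic, and $\int_{\partial\Sigma}x_a=\int_{\partial\Sigma}\partial_\eta x_a=0$. Hence $x_a$ takes both signs on $\Sigma$.

The index of $\Sigma$ is the index of the second variation form
$$Q(u)=\int_\Sigma\big(|\nabla u|^2-|A|^2u^2\big)-\int_{\partial\Sigma}u^2 .$$
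Put $L=\Delta+|A|^2$. The kernel of $Q$ consists of the solutions of $Lu=0$ with $\partial_\eta u=u$ on $\partial\Sigma$.

## 3. A canonical 4-sweepout

**Proposition 1.** *We have $\omega_4\le|\Sigma|$. If equality holds, then $\Sigma$ has index at most four.*

### 3.1. Hyperbolic equidistants

For $a\in S^2$ and $r\in[-1,1]$, put
$$B_{a,r}=B\cap\{x_a>r\},\qquad B_a=B_{a,0},\qquad\Sigma_a=\Sigma\cap\{x_a>0\}.$$
Give $\{x_a>0\}$ the hyperbolic metric $x_a^{-2}|dx|^2$. Its distance satisfies
$$\cosh d(x,y)=1+\frac{|x-y|^2}{2x_ay_a}.\tag{3}$$
In this metric $B_a$ is convex, and $\Sigma_a$ is closed and nonempty.

For $y\in B_a$, let $t_a(y)=\pm\tanh d(y,\Sigma_a)$, with the minus sign when $y\in E$. By (3), this is jointly continuous in $(a,y)$. Define
$$E_a(\tau)=\{y\in B_a:t_a(y)<\tau\},\qquad-1\le\tau\le1 .$$
Thus $E_a(-1)=\emptyset$, $E_a(0)=E\cap B_a$ and $E_a(1)=B_a$.

Consider the hyperbolic geodesic through $x\in\Sigma_a$ in direction $\nu$. Its point at signed distance $\operatorname{artanh}\tau$ is
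$$p(x)=x+\frac{x_a}{1-\tau\nu_a}\,z,\qquad z=\tau\nu-\big(1-\sqrt{1-\tau^2}\big)a .$$
Put $\rho=\tau x_a/(1-\tau\nu_a)$. Differentiation gives
$$dp=I\circ(\mathrm{Id}+\rho\,d\nu),\qquad I(e)=e+\frac{e\cdot a}{1-\tau\nu_a}\,z\quad(e\in T_x\Sigma).$$
The map $I$ is an isometry, because
$$|z|^2=2\big(1-\sqrt{1-\tau^2}\big)(1-\tau\nu_a),\qquad z\cdot e=-\big(1-\sqrt{1-\tau^2}\big)\,e\cdot a .$$
So the Euclidean Jacobian of $p$ is $|1-\rho^2\kappa^2|$.

**Lemma 2.** *If $y\in B_a$ and $t_a(y)=\tau$, then $y=p(x)$ for an interior point $x\in\Sigma_a$ at which $|\rho|\kappa\le1$.*

*Proof.* Assume $\tau\neq0$, the other case being trivial. Let $x\in\Sigma_a$ be a hyperbolically nearest point to $y$. By (3), it minimizes $|x-y|^2/x_a$. Along $\partial\Sigma$,
$$\partial_\eta\frac{|x-y|^2}{x_a}=\frac{2(1-x\cdot y)-|x-y|^2}{x_a}=\frac{1-|y|^2}{x_a}>0 .$$
Hence $x$ is an interior point. The minimizing geodesic from $x$ to $y$ is normal to $\Sigma$, stays in $B_a$, and does not meet $\Sigma$ again. Therefore $y=p(x)$.

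The open hyperbolic ball about $y$ of radius $d(x,y)$ misses $\Sigma$ and is tangent to it at $x$. It is a Euclidean ball of radius $y_a\sinh d(x,y)=|\rho|$. Since the principal curvatures are $\pm\kappa$, this forces $|\rho|\kappa\le1$. ∎

### 3.2. Moving the two halves

For $w=(a,\sigma,\tau)\in S^2\times[-1,1]^2$, define
$$\Phi(w)=E_a(\sigma)\cup E_{-a}(\tau).$$
Then $\Phi(a,\sigma,\tau)=\Phi(-a,\tau,\sigma)$. The level sets of $t_a$ have zero volume by Lemma 2, so $\Phi$ is continuous.

Define $p_w,\rho_w,I_w$ using $(a,\sigma)$ on $\Sigma_a$ and $(-a,\tau)$ on $\Sigma_{-a}$. By (2), they are defined almost everywhere, even when $|\sigma|=1$ or $|\tau|=1$. Define a varifold $V_w$, with mass $m(w)$, by
$$V_w(\phi)=\int_\Sigma\phi\big(p_w,\ I_w(T\Sigma)\big)\,(1-\rho_w^2\kappa^2)_+ .$$
By (2) and dominated convergence, $V_w$ and $m(w)$ are continuous in $w$. Both $\Sigma_a$ and $\Sigma_{-a}$ have positive area, so
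$$m(w)\le|\Sigma|,\quad\text{with equality exactly when }\sigma=\tau=0.\tag{4}$$
In the equality case $V_w$ is the varifold of $\Sigma$.

Suppose $|\sigma|,|\tau|<1$. By (3), $|t_{\pm a}(y)|\to1$ as $y$ approaches a point of $(B\cap a^\perp)\setminus\Sigma$. So $\Phi(w)$ agrees with $E$ near each such point, and **no boundary is created on the cutting plane**.

The essential boundary of $\Phi(w)$ therefore lies in
$$\{t_a=\sigma\}\cup\{t_{-a}=\tau\}\cup(\Sigma\cap a^\perp),$$
and the last set has zero area. By Lemma 2, the area formula and Federer's criterion, $\Phi(w)$ has finite perimeter and its boundary varifold satisfies
$$|\partial\Phi(w)|\le V_w .\tag{5}$$
By lower semicontinuity, the resulting inequality of measures $P(\Phi(w);\cdot)\le\|V_w\|$ extends to all of $S^2\times[-1,1]^2$.

The measures $\|V_w\|$ have no atoms, by the area formula, and they form a weakly compact family. Hence $\Phi$ has no concentration.

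### 3.3. Closing up the family

If $F\subset B_a$ and $0\le r\le1$, then
$$P(F\cap B_{a,r})\le P(F).\tag{6}$$
To see this, follow the line in direction $-a$ from a point of $F\cap\{x_a=r\}$. It enters $\{x_a<0\}$, where $F$ is absent, before leaving $B$. One-dimensional slicing gives $\mathcal H^2(F\cap\{x_a=r\})\le P(F;B\cap\{x_a<r\})$ for almost every $r$. This proves (6) for almost every $r$, and lower semicontinuity gives the rest.

Let $D$ be the cross $([-2,2]\times[-1,1])\cup([-1,1]\times[-2,2])$. Extend $\Phi$ to $S^2\times D$ by setting, for $0\le r\le1$ and $|\tau|\le1$,
$$\Phi(a,1+r,\tau)=\Phi(a,1,\tau)\cup B_{a,-r},\qquad\Phi(a,-1-r,\tau)=\Phi(a,-1,\tau)\setminus B_{a,-r},$$
and by the symmetry $\Phi(a,\sigma,\tau)=\Phi(-a,\tau,\sigma)$. Extend $m$ so that it is independent of $r$.

Apply (6), with $-a$ in place of $a$, to $B\setminus\Phi(a,1,\tau)$ and to $\Phi(a,-1,\tau)$. This gives $P(\Phi(w))\le m(w)$ everywhere. There is still no concentration, since only planar pieces of boundary have been added.

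The family descends to the compact 4-manifold with boundary
$$M=(S^2\times D)\big/\big((a,\sigma,\tau)\sim(-a,\tau,\sigma)\big).$$
The sets $B_{a,r}$ form a 3-sphere $\mathcal S$ with poles $\emptyset$ and $B$, on which complementation is the antipodal map.

On eight of the twelve edges of $D$, the value of $\Phi$ is $\emptyset$ or $B$. The other four edges are identified in pairs, and on them
$$\Phi(a,1+r,-1)=B_{a,-r},\qquad\Phi(a,1,-1-r)=B_{a,r}.$$
Thus $\Phi$ maps $\partial M$ to $\mathcal S$, and it is a homeomorphism over the complement of the poles. It has degree one mod 2.

Attach two copies of $M$ to $\mathcal S$, one by $\Phi|_{\partial M}$ and the other by its complement. The resulting space $\tilde X$ has a free involution and carries an odd family $\Psi$ extending $\Phi$. Its quotient is $X=M\cup\mathbb{RP}^3$. This has the homotopy type of a finite complex, and we may replace it by one.

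Extend $\partial M\to\mathcal S=S^3$ to a map from $M$ to the upper hemisphere of $S^4$, and then equivariantly to $\tilde X\to S^4$. The quotient map $X\to\mathbb{RP}^4$ classifies the double cover. With $\mathbb Z_2$ coefficients, the degree computation shows that
$$H^4(\mathbb{RP}^4,\mathbb{RP}^3)\to H^4(X,\mathbb{RP}^3)=H^4(M,\partial M)$$
is an isomorphism. The coboundary $H^3(\mathbb{RP}^3)\to H^4(\mathbb{RP}^4,\mathbb{RP}^3)$ vanishes. By naturality the coboundary for $X$ vanishes too, so $H^4(X,\mathbb{RP}^3)$ injects into $H^4(X)$. Therefore $\lambda^4\neq0$.

So $\Psi$ is a 4-sweepout, and (4) gives $\omega_4\le|\Sigma|$.

### 3.4. The index bound

We use a simple case of the deformation idea of [MN2]. Put
$$N_\varepsilon=\{|\sigma|,|\tau|\le\varepsilon\}\subset M,\qquad\chi=\big(1-\max(|\sigma|,|\tau|)/\varepsilon\big)_+ .$$

Suppose that $Q$ is negative definite on a space with basis $u_1,\dots,u_5$ of smooth functions. Extend each $u_i\nu$ to a compactly supported vector field $Z_i$ on $\mathbb R^3$ tangent to $\partial B$. For $v\in\mathbb R^5$, let $\varphi_v$ be the time-one flow of $\sum v_iZ_i$. Let $\alpha(w,v)$ be the mass of $(\varphi_v)_\#V_w$.

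By continuity of $V_w$, there are $\varepsilon\in(0,1)$ and $c>0$ such that $D_v^2\alpha\le-2c\,\mathrm{Id}$ for $w\in N_\varepsilon$ and $|v|\le\varepsilon$.

Fix $\delta>0$. Since $\dim N_\varepsilon=4$, the map $\nabla_v\alpha(\cdot,0):N_\varepsilon\to\mathbb R^5$ is uniformly within $\delta$ of a continuous nowhere vanishing map $g$. Put $v(w)=-\varepsilon\chi\,g/|g|$. By (5) and Taylor's formula,
$$P\big(\varphi_{v(w)}(\Phi(w))\big)\le m(w)-c\varepsilon^2\chi(w)^2+\varepsilon\delta .$$
By (4), the maximum of $m-c\varepsilon^2\chi^2$ on $M$ is less than $|\Sigma|$. Make the same change on both copies of $M$. For small $\delta$, the resulting 4-sweepout shows that $\omega_4<|\Sigma|$. This proves Proposition 1. ∎

## 4. Cutting a 4-sweepout into octants

An *octant* is the image of $O_0=B\cap\{x_1,x_2,x_3>0\}$ under an orthogonal map. The octants form the manifold $\mathcal O=O(3)/S_3$. For $F\subset O_0$, write $P_0(F)=P(F;O_0)$. Reflecting $F$ gives a $G$-invariant set $\hat F$ with $P(\hat F)=8P_0(F)$.

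### 4.1. Subsets of an octant with small perimeter

The first lemma is a standard type of interpolation (compare [CL]). It uses Falconer's slicing estimate [Fa].

**Lemma 3.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Any two sets $F,F'\subset O_0$ of finite perimeter with $|F\triangle F'|<\delta$ are joined by a continuous path with no concentration, along which $P_0\le\max(P_0(F),P_0(F'))+\varepsilon$.*

*Proof.* Let $S=F\triangle F'$ and $s_\theta(t)=\mathcal H^2(S\cap\{x_\theta=t\})$. The Fourier transform of $s_\theta$ is $\xi\mapsto\widehat{1_S}(\xi\theta)$. Plancherel's theorem in polar coordinates gives
$$\int_{S^2}\int_{\mathbb R}|s_\theta'|^2\,dt\,d\theta=C|S| .$$
Since $s_\theta$ is supported in $[-1,1]$, some $\theta$ satisfies $s_\theta\le C'\sqrt\delta$ almost everywhere.

Let $F_*$ minimize $P_0$ among sets between $F\cap F'$ and $F\cup F'$. Let $F_t$ agree with $F_*$ on $\{x_\theta<t\}$ and with $F$ elsewhere. Let $\tilde F_t$ be given by the opposite choices. For almost every $t$,
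$$P_0(F_t)+P_0(\tilde F_t)\le P_0(F)+P_0(F_*)+2s_\theta(t).$$
Since $P_0(\tilde F_t)\ge P_0(F_*)$, we obtain $P_0(F_t)\le P_0(F)+2C'\sqrt\delta$. By lower semicontinuity this holds for all $t$.

The boundary of $F_t$ lies in those of $F$ and $F_*$ together with a plane, so there is no concentration. This joins $F$ to $F_*$. Join $F'$ to $F_*$ in the same way. ∎

**Lemma 4.** *The only $L^1$-local minimizers of $P_0$ are $\emptyset$ and $O_0$.*

*Proof.* Let $F$ be a local minimizer. Every $E'\subset B$ close to $\hat F$ satisfies
$$P(E')\ge\sum_{g\in G}P(E';gO_0)\ge8P_0(F)=P(\hat F).$$
So $\hat F$ locally minimizes $P$.

The Möbius translations $f_v$ of $B$ have conformal factor $(1-|v|^2)/(1-2v\cdot x+|v|^2|x|^2)$. For $v=te_i$, its square is
$$1+4tx_i+t^2(12x_i^2-2|x|^2-2)+O(t^3).$$
The average of $P(f_v(\hat F))$ over the six vectors $v=\pm te_i$ is therefore
$$P(\hat F)-2t^2\int_{B\cap\partial^*\hat F}(1-|x|^2)+O(t^3).$$
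Local minimality forces $P(\hat F)=0$. ∎

**Lemma 5.** *Let $0<\mu<\omega^G/8$. There is a continuous real function $\ell$ on the measurable subsets of $O_0$, invariant under permutations of the coordinates, such that*
$$\ell(O_0\setminus F)=-\ell(F),\qquad\ell(F)=0\ \Longrightarrow\ P_0(F)>\mu .$$

*Proof.* The space $\mathcal U=\{F:P_0(F)\le\mu\}$ is compact. Choose $\varepsilon$ with $8(\mu+\varepsilon)<\omega^G$, and take $\delta$ from Lemma 3. Call two elements of $\mathcal U$ equivalent if they are joined by a finite chain in $\mathcal U$ with steps of length less than $\delta$. The equivalence classes are open and closed in $\mathcal U$.

On each class, $P_0$ attains its minimum. A minimizer is a local minimizer among all subsets of $O_0$, since any better competitor within distance $\delta$ would belong to the same class. By Lemma 4, every class contains $\emptyset$ or $O_0$.

No class contains both. Otherwise Lemma 3 and reflection would give $\omega^G\le8(\mu+\varepsilon)$.

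So there are exactly two classes, $\mathcal U_-\ni\emptyset$ and $\mathcal U_+\ni O_0$. Permutations preserve them, and complementation exchanges them. Take $\ell(F)=\operatorname{dist}(F,\mathcal U_-)-\operatorname{dist}(F,\mathcal U_+)$. ∎

By permutation invariance, $\ell$ is well defined on the subsets of any octant.

### 4.2. Moving partitions

A *cross* in a plane is an unordered pair of orthogonal lines through the origin. Let $Y$ be the space of triples $(b,C_+,C_-)$, where $b\in S^2$ and $C_\pm$ are crosses in $b^\perp$, modulo
$$(b,C_+,C_-)\sim(-b,C_-,C_+).$$
This is a closed 4-manifold, fibred in tori over $\mathbb{RP}^2$.

A point $y\in Y$ partitions $B$ into eight octants. We cut $B_b$ along the two planes spanned by $b$ and the lines of $C_+$, and we cut $B_{-b}$ likewise using $C_-$. It is essential that the two halves rotate independently. We write $O\in y$ for these octants.

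Let $\mathcal E\to Y$ be the rank eight vector bundle of real functions on the set of octants of $y$.

**Lemma 6.** *The Stiefel–Whitney class $w_4(\mathcal E)$ is nonzero.*

*Proof.* Label the four octants in each half by the unit vectors $d\in b^\perp$ bisecting their bases. Let $\mathcal E'$ be the rank six subbundle of functions which have the form $d\mapsto c_\pm+v_\pm\cdot d$ on the two halves, with $c_\pm\in\mathbb R$ and $v_\pm\in b^\perp$.

Let $\gamma$ be the tautological line bundle over $\mathbb{RP}^2$. Taking the sum and difference of $(c_+,v_+)$ and $(c_-,v_-)$ identifies $\mathcal E'$ with the pullback of
$$(\mathbb R\oplus\gamma^\perp)\otimes(\mathbb R\oplus\gamma)\cong\mathbb R^4\oplus T\mathbb{RP}^2 .$$
Thus $w(\mathcal E')=1+h+h^2$, where $h$ is the pullback of $w_1(\gamma)$.

The orthogonal complement $\mathcal E''$ has rank two. It is spanned by the functions which alternate in sign around one half and vanish on the other. Rotating a cross by $\pi/2$ is a closed loop in $Y$, and it reverses the corresponding function. So, on a torus fibre, $\mathcal E''$ is the sum of the Möbius bundles of the two circle factors. Hence $w_2(\mathcal E'')$ is nonzero on the fibre.

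Since $h^2$ is Poincaré dual to the fibre, $w_4(\mathcal E)=h^2\,w_2(\mathcal E'')\ne0$. ∎

**Proposition 7.** *Let $\tilde X\to X$ satisfy $\lambda^4\neq0$. Let $\Psi(x,O)\subset O$ depend continuously on $(x,O)\in\tilde X\times\mathcal O$, with $\Psi(-x,O)=O\setminus\Psi(x,O)$. Then*
$$\sup_{x\in\tilde X,\ y\in Y}\ \sum_{O\in y}P\big(\Psi(x,O);O\big)\ge\omega^G .$$
*In particular, $\omega_4\ge\omega^G$.*

*Proof.* Fix $0<\mu<\omega^G/8$ and take $\ell$ from Lemma 5. Let $\Lambda$ be the line bundle associated with $\tilde X$. The eight numbers $\ell(\Psi(x,O))$, $O\in y$, define a continuous section of $\Lambda\otimes\mathcal E$ over $X\times Y$. We have
$$w_8(\Lambda\otimes\mathcal E)=\sum_j\lambda^{8-j}\times w_j(\mathcal E).$$
The Künneth component $\lambda^4\times w_4(\mathcal E)$ is nonzero, so the section has a zero. At that zero all eight perimeters exceed $\mu$. Now let $\mu\uparrow\omega^G/8$.

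For the last assertion, take $\Psi(x,O)=\Psi(x)\cap O$ for a 4-sweepout $\Psi$. ∎

## 5. Symmetric surfaces of index four

The next lemma is known [De, Tr]. We include its short proof.

**Lemma 8.** *If $\Sigma$ has index at most four, then $\zeta=x\cdot\nu$ has no zero in the interior of $\Sigma$. Consequently $0\notin\Sigma$, and every ray from the origin meets the interior of $\Sigma$ at most once.*

*Proof.* We have $L\zeta=L\nu_a=0$, and $\zeta=0$ on $\partial\Sigma$. Since $\Sigma$ is not flat, neither $\zeta$ nor any $\nu_a$ vanishes identically.

We first recall the identity $Q(\nu_a)=-2\int_\Sigma\nu_a^2$ from [FS2]. The function $u=\frac12(1+|x|^2)\nu_a-x_a\zeta$ satisfies $Lu=2\nu_a$. On $\partial\Sigma$ it satisfies $\partial_\eta u=u=\nu_a$, because $\eta$ is a principal direction. Hence $Q(\nu_a)=Q(u,\nu_a)=-2\int_\Sigma\nu_a^2$.

Let $\phi>0$ be the first Dirichlet eigenfunction of $-L$. Its eigenvalue is at most zero, because of $\zeta$. Suppose it is negative. A function vanishing on $\partial\Sigma$ is $Q$-orthogonal to every solution of $Lu=0$. So $Q$ is negative definite on the four-dimensional span of $\phi,\nu_1,\nu_2,\nu_3$, and therefore nonnegative on its $Q$-orthogonal complement.

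That complement contains $\zeta$, and $Q(\zeta)=0$. Hence $\zeta\in\ker Q$, so $\partial_\eta\zeta=\zeta=0$ on $\partial\Sigma$. Unique continuation gives $\zeta\equiv0$, a contradiction.

Thus the eigenvalue is zero, and $\zeta$ is a nonzero multiple of $\phi$. Every ray therefore crosses $\Sigma$ transversally and always from the same side, so it crosses at most once. ∎

**Proposition 9.** *If $\Sigma$ is $G$-invariant and has index at most four, then it is congruent to $K$.*

*Proof.* Each coordinate reflection fixes a point of $B\setminus\Sigma$, so it preserves $E$. Hence $\nu$ is $G$-equivariant.

The isotypic components of $H^1(\Sigma)$ under $G$ are mutually $Q$-orthogonal. The functions $1,x_1,x_2,x_3$ lie in four different components, and
$$Q(1)<0,\qquad Q(x_i)=-\int_\Sigma|A|^2x_i^2<0 .$$
So $Q\ge0$ on the components containing $x_1x_2$, $x_1x_3$ and $x_2x_3$.

Consider the tangent vector field $R=x\times\nu$. Its coordinates $R_k$ are the normal speeds of rotations, so they lie in $\ker Q$. If some $R_k$ vanishes identically, then $\Sigma$ is a rotationally symmetric piece of a catenoid, and (F2) finishes the proof. Assume that none does.

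*Signs of $R$.* The function $R_3=x_1\nu_2-x_2\nu_1$ has the symmetry of $x_1x_2$, and so vanishes where $x_1x_2=0$. Therefore $u=\operatorname{sgn}(x_1x_2)|R_3|$ is Lipschitz, has the same symmetry, and satisfies $Q(u)=0$. Since $Q\geq0$ on this component, $u\in\ker Q$. Unique continuation gives $u=\pm R_3$.

Apply the strong maximum principle, and argue likewise for $R_1$ and $R_2$. We obtain signs $\epsilon_k\in\{\pm1\}$ such that, for $\{i,j,k\}=\{1,2,3\}$,
$$\operatorname{sgn}R_k=\epsilon_k\operatorname{sgn}(x_ix_j)\quad\text{in the interior of }\Sigma.\tag{7}$$
Since $x\cdot R=0$, the three signs are not all equal. Thus exactly one pair of them agrees.

*Zeros of $R$.* On $\partial\Sigma$ we have $|R|=1$. By (7), all zeros of $R$ lie on the coordinate axes. By Lemma 8, there is at most one on each half-axis.

At a zero on the $x_3$-axis the tangent plane is horizontal, so $(x_1,x_2)$ are local coordinates. By (7), $R$ is linearly homotopic, without new zeros, to $\pm(\epsilon_1x_2,\epsilon_2x_1)$. Its index there is $-\epsilon_1\epsilon_2$. The same computation applies on the other axes. Hence at most two zeros have index $-1$, and all the others have index $+1$.

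The field $R$ is a rotation by a right angle of $\frac12\nabla|x|^2$, which points outward on $\partial\Sigma$. The minimum of $|x|^2$ is attained at two or more interior points, since $\Sigma=-\Sigma$ and $0\notin\Sigma$. These are zeros of index $+1$.

By the Poincaré–Hopf theorem, the Euler characteristic of $\Sigma$ is at least $2-2=0$. So $\Sigma$ is a disc or an annulus, and (F2) applies. ∎

## 6. Proof of Theorems A and B

### 6.1. The width and the inequality

By (1), Proposition 7, and Proposition 1 applied to $K$,
$$\pi<\omega^G\le\omega_4\le|K|<2\pi .$$
By (F4) and (F1), $\omega^G$ is the area of a single connected $G$-invariant surface $\Sigma_0$, with multiplicity one. It is not flat, since its area exceeds $\pi$. Proposition 1 gives
$$\omega_4\le|\Sigma_0|=\omega^G\le\omega_4 .$$
So equality holds, and $\Sigma_0$ has index at most four. By Proposition 9, it is congruent to $K$. Therefore
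$$\omega^G=\omega_4=|K| .$$
This proves Theorem B.

Now let $\Sigma$ be as in Theorem A. If $|\Sigma|\ge2\pi$, there is nothing to prove. Otherwise $\Sigma$ is embedded by (F1), and Proposition 1 gives $|\Sigma|\ge\omega_4=|K|$.

### 6.2. The equality case

Suppose $|\Sigma|=|K|$. By Proposition 1, $\Sigma$ has index at most four. By Proposition 9, it suffices to find three mutually orthogonal planes of symmetry through the origin.

Call a smooth compactly supported vector field *admissible* for an octant $O$ if it is tangent to all four faces of $O$. Its flow then preserves $O$. Call $O$ *stationary* if $\int_{\Sigma\cap O}\operatorname{div}_\Sigma Z=0$ for every admissible $Z$. Since $\Sigma\cap\partial O$ has zero area, these integrals vary continuously when $O$ and $Z$ are rotated together. So the non-stationary octants form an open subset of $\mathcal O$.

**Step 1: some partition $y\in Y$ has eight stationary octants.**

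Suppose not. By compactness of $Y$, there is a compact set $\mathcal K$ of non-stationary octants which contains an octant of every partition. Choose a compact neighbourhood $\mathcal K'$ of $\mathcal K$ consisting of non-stationary octants. Choose a continuous $\psi:\mathcal O\to[0,1]$, supported in $\mathcal K'$ and equal to one on $\mathcal K$.

A partition of unity gives admissible fields $Z_O$, depending continuously on $O\in\mathcal K'$, such that
$$\int_{\Sigma\cap O}\operatorname{div}_\Sigma Z_O\le-2 .$$
Let $\varphi_{O,t}$ be their flows.

We use $\Phi,V_w,m,N_\varepsilon,\chi$ from Section 3. The restriction $V_w\llcorner O$ is continuous in $(w,O)$ at all points with $\sigma=\tau=0$, again because $\Sigma\cap\partial O$ has zero area. So, for small $\varepsilon$,
$$\frac d{dt}\operatorname{Mass}\big((\varphi_{O,t})_\#(V_w\llcorner O)\big)\le-1\qquad(w\in N_\varepsilon,\ O\in\mathcal K',\ 0\le t\le\varepsilon).$$

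Define
$$\Psi(w,O)=\varphi_{O,\,\varepsilon\chi(w)\psi(O)}\big(\Phi(w)\cap O\big),$$
with no deformation where $\chi\psi=0$. Extend this to $\tilde X$ by complementation. By (5), for every $w\in M$ and $y\in Y$,
$$\sum_{O\in y}P\big(\Psi(w,O);O\big)\le m(w)-\varepsilon\chi(w).$$
By (4), the maximum of the right side is less than $|\Sigma|=\omega^G$. This contradicts Proposition 7.

**Step 2: such a partition gives three symmetries.**

Write $y=(b,C_+,C_-)$. Suppose $\Sigma$ crosses the interior of a flat face of a stationary octant transversally. The first variation formula then shows that it crosses orthogonally.

Every plane through the origin meets the interior of $\Sigma$ transversally along some arc, because the corresponding harmonic coordinate function changes sign. By Lemma 8, no such arc contains a radial segment.

For the plane $b^\perp$, some subarc therefore lies in the interior of a face, and $\Sigma$ is orthogonal to $b^\perp$ along it. By Schwarz reflection and unique continuation, $\Sigma$ is symmetric in $b^\perp$.

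Next take either of the two planes determined by $C_+$. By the symmetry just proved, we may choose its arc inside $B_b$. The same argument shows that $\Sigma$ is symmetric in this plane.

These three planes are mutually orthogonal. This proves Theorem A. ∎

## 7. Proof of Corollary C

The disc and $K$ show that $\beta(\pi)=\beta(|K|)=0$. Conversely, let $f_j\in\mathcal M(\partial B)$ have area $s\le|K|$ and $\mathcal W(f_j)\to0$. By Theorem A and (F1), it suffices to produce a smooth free boundary minimal surface of area $s$.

By Simon's monotonicity formula [KS, Appendix A], the surfaces stay in a bounded set. The divergence theorem for the field $x$ then shows that their boundary lengths $L_j$ tend to $2s$. By Allard's compactness theorem [Al], a subsequence converges to an integral varifold $V$ of mass $s$. It is stationary away from $\partial B$, and so it is supported in $\overline B$ by the convex hull property.

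Identify $B$ conformally with a hemisphere of $S^3\subset\mathbb R^4$, and double $f_j$ by reflection. The boundary of $f_j$ has Euclidean geodesic curvature one. By Gauss–Bonnet and conformal invariance, the doubles are closed $C^{1,1}$ surfaces with Willmore energy
$$2\big(\mathcal W(f_j)+L_j\big)\to4s<8\pi .$$
They converge to the double $\hat V$ of $V$. This varifold has $L^2$ mean curvature, and its density is less than two everywhere by the Li–Yau inequality [KS, Appendix A].

By White's theorem [Wh], having zero boundary mod 2 is preserved under limits of integral varifolds with locally bounded first variation. So $\hat V$ and its tangent cones have this property. The link of a tangent cone is thus a stationary geodesic net of length less than $4\pi$, whose vertices have even degree, counted with multiplicity. The density bound makes each degree less than four. The link is therefore a single great circle, and $\hat V$ has density one at every point of its support.

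In particular $V$ gives no mass to $\partial B$, where doubling would produce even multiplicity. On the two open hemispheres $\hat V$ is a conformal image of a stationary varifold, so its mean curvature is bounded. By Allard's regularity theorem, $\hat V$ is an embedded $C^{1,\alpha}$ surface.

This surface is symmetric in the equator and contains no open piece of it. Hence it meets the equator orthogonally. So $V$ is a $C^{1,\alpha}$ free boundary minimal surface of area $s$, and it is smooth by elliptic regularity. ∎

**Remark.** We have not shown that every free boundary minimal surface of index four is the critical catenoid. Proposition 9 gives this only in the symmetric case, and Proposition 7 makes the general statement unnecessary here.
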